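\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dist}{dist}

\title{Brittle fracture in linearly elastic shells}
\author{Claude}
\date{Autonomous unpublished manuscript}

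\begin{document}

\begin{abstract}
We compute the $\Gamma$-limits, as the thickness $h$ tends to zero, of the three-dimensional Griffith energy of a linearly elastic shell in the membrane and flexural regimes, with no restriction on displacements or cracks. The membrane limit is not the classical membrane energy plus the length of the crack. Cracks of vanishing total length release every strain except the extension of straight lines contained in the midsurface. Thus the limit is zero on non-ruled analytic surfaces, and is an explicit energy carried by the rulings on ruled ones. For a clamped shell of positive curvature the minimal energy in this regime is $h^{2/7+o(1)}$, whereas it is of order one if cracks are forbidden. In the flexural regime we obtain, on every smooth surface, the classical bending energy plus the length of cracks and hinges, together with the convergence of minima.
\end{abstract}

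\maketitle

\section{Introduction}

In the variational theory of brittle fracture \cite{FM}, a linearly elastic body minimizes the sum of its elastic energy and the area of its cracks. The natural domain of this functional is Dal Maso's space $GSBD^2$ \cite{DM}. For a shell $S_h$ of thickness $h$ around a surface $S\subset\R^3$, one is led to
\begin{equation}\label{e:G}
\G^\beta_h(u)=\frac1{h^{1+\beta}}\int_{S_h}Q(e(u))\,\di y+\frac1h\,\HH^2(J_u),
\end{equation}
where $e(u)$ is the approximate symmetric gradient, $J_u$ is the jump set, and $Q$ is a positive definite quadratic form. The exponent $\beta$ corresponds to displacements of amplitude $h^{-\beta/2}$. Without cracks the asymptotics of \eqref{e:G} are classical \cite{Ci}. The choice $\beta=0$ gives the membrane theory, governed by the linearized change of metric $\gamma(u)$. The choice $\beta=2$ gives the flexural theory, governed by the linearized change of curvature $\rho(u)$ under the constraint $\gamma(u)=0$.

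With cracks, reduced models have been derived for plates \cite{BH,ATp} and beams \cite{GG,Sc}, and for shells whose displacement is constrained to be normal to $S$ \cite{ABMP}. Almi and Tasso \cite{AT} introduced functions of generalized bounded deformation on a Riemannian manifold with the general shell problem in view, and left the dimension reduction open. Harutyunyan \cite{Ha} has recently proved Korn inequalities in $GSBD^p$ for thin domains. He also announces a companion work on $\Gamma$-limits comparing fracture with bending. We have not seen that work, which may overlap with our Theorem~\ref{t:flex}.

In this paper we carry out the reduction in both regimes. For $\beta=0$, the results on plates suggest the limit
\begin{equation}\label{e:formal}
\int_S Q_x(\gamma(u))\,\di\HH^2+\HH^1(J_u),
\end{equation}
where $Q_x$ is the usual reduced form. Our first result is that this is false. The reason can be seen from the slicing along geodesics on which \cite{AT} is based. If $c$ is a geodesic of $S$, $n$ is the normal and $b$ is the second fundamental form, then
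\[
\frac{\di}{\di s}\big(u(c)\cdot\dot c\big)=\gamma(u)(\dot c,\dot c)+b(\dot c,\dot c)\,u\cdot n .
\]
Once cracks are allowed, nothing controls $u\cdot n$, and the identity is useful only when $c$ is a straight line. Theorem~\ref{t:mem} shows that straight lines are indeed all that survives. Suppose that $S$ carries $k\in\{0,1,2\}$ families of rulings, with directions $\tau_i$, and is otherwise nondegenerate in the sense of Definition~\ref{d:type}. Then the $\Gamma$-limit of $\G_h^0$, with Dirichlet conditions, is
\[
\int_S W\big(x,(\partial_{\tau_i}(u\cdot\tau_i))_{i\le k}\big)\,\di\HH^2+\int_S\phi\big(x,(\mu_i(u))_{i\le k}\big).
\]
Here $\mu_i(u)$ counts the jumps of $u\cdot\tau_i$ along the $i$-th family, and $W$ and $\phi$ are explicit. On a sphere, a torus, or any other analytic surface with no ruled piece, the limit is zero.

This loss of stiffness is seen by the minimal energies, so it does not come from the choice of topology. In Theorem~\ref{t:scal} we quantify it for a shell of positive curvature whose boundary is held in rigid grips that are displaced relative to each other. We prove that a crack of area $h\ell$, with $\ell$ small, can lower the elastic energy at most by a factor of order $h^2/(h^2+\ell^6)$, and that
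\[
\inf\G_h^0=h^{2/7+o(1)} .
\]
More generally, we find the exponent for every $\beta<2$. It shows that fracture changes the order of the minimal energy as soon as the amplitude of the displacement exceeds $h^{1/6}$ by a power of $h$.

For $\beta=2$ the expected model is correct. Theorem~\ref{t:flex} gives, on every smooth surface, compactness and $\Gamma$-convergence to $\frac1{12}\int_SQ_x(\rho(u))$ plus the length of the set where the displacement or the rotation jumps.

The first two results have several forerunners. Cohn-Vossen \cite{CV} proved that a closed convex surface loses its rigidity when an arbitrarily small piece is removed. Lions and Sanchez-Palencia \cite{LS} showed that an elliptic membrane with a free edge is ill posed, or \emph{sensitive}. Folias \cite{Fo} computed how curvature amplifies the stress at a given crack. In these works the hole or the crack is prescribed, whereas here it is an unknown and its size is penalized. Our upper bound for $\beta=0$ rests on a duality argument: self-equilibrated membrane stresses that vanish near finer and finer lattices can only converge to tensions along rulings. The lower bounds use the Korn--Poincar\'e inequality of Cagnetti, Chambolle and Scardia \cite{CCS} at the scale $h$. For the exponent $2/7$ we use it a second time, on ellipsoids of size $\delta\times\delta\times\delta^2$ with $\delta$ adapted to the crack.

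\subsection*{Outlook.}
For $0<\beta<2$ we identify the limit only for clamped shells of positive curvature. On ruled surfaces the membrane limit is not coercive, and we do not prove that minima converge. We do not treat shallow shells, whose curvature vanishes with $h$. Finally, the displacements that release the membrane energy are large near the cracks, so it would be interesting to know how much of the effect persists in a geometrically nonlinear theory.

\subsection*{Plan of the paper.}
Section~\ref{s:pre} fixes the setting and recalls the known results we use. In Section~\ref{s:app} we approximate a displacement of $S_h$ by a field of rigid motions on $S$. The membrane limit, the scaling law and the flexural limit are proved in Sections~\ref{s:mem}, \ref{s:scal} and~\ref{s:flex}, which can be read independently.

\section{Preliminaries and notation}\label{s:pre}

\subsection{Basic notation}
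Let $\Sigma\subset\R^3$ be a smooth embedded oriented surface without boundary, with unit normal $n$, second fundamental form $b$ and Gauss curvature $K$. Let $S\Subset\Sigma$ be open and connected, with smooth and possibly empty boundary. We write $\pi$ for the nearest point projection onto $\Sigma$, $B_r(x)$ for balls of $\R^3$, and $|A|$ for the area or the volume of a set. Integrals on $S$ are taken with respect to the area. The constants $c,C>0$ never depend on $h$, and $h\to0$ always along a sequence.

We use the spaces $SBV$ and $GSBV$ and Caccioppoli partitions \cite{AFP} on $S$ through charts, and componentwise for vector-valued maps. The exponent $2$ means that $\nabla f\in L^2$ and $\HH^1(J_f)<\infty$. The jump set of a $GSBV$ function is the union of those of its truncations.

For $u\colon S\to\R^3$, the membrane strain is the symmetric bilinear form on $T_x\Sigma$ given by $\gamma(u)(\tau,\tau):=\partial_\tau u\cdot\tau$. In particular $\gamma(\psi n)=-\psi b$. Where $K>0$, let $\Pi$ be the orthogonal projection onto the plane $b^\perp$ of the forms orthogonal to $b$, and set
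\[
\LL w:=\Pi\gamma(w)\qquad\text{for tangent fields }w .
\]
Then $\Pi\gamma(u)=\LL u_{\rm tan}$, where $u_{\rm tan}$ is the tangential part of $u$. The operator $\LL$ acts between bundles of rank two. It is elliptic, because $\sym(\xi\otimes w)$ is never definite and so is never a nonzero multiple of $b$.

Let $\RR$ be the space of infinitesimal rigid motions. We write the value of $R\in\RR$ at $y$ as $R[y]=a+\omega\times y$. For a field $R\colon S\to\RR$, the symbol $\nabla R[x]$ denotes the linear map $\tau\mapsto(\partial_\tau R(x))[x]$. The displacement $\hat R(y):=R(\pi(y))[y]$ satisfies
\begin{equation}\label{e:hat}
e(\hat R)(y)\zeta\cdot\zeta=\big(\partial_\tau R[x]+s\,\partial_\tau\omega\times n\big)\cdot\zeta,
\qquad y=x+sn(x),\quad \tau=D\pi(y)\zeta .
\end{equation}

\subsection{The Griffith energy of a shell}
Set $I:=(-\frac12,\frac12)$, $\Phi_h(x,t):=x+ht\,n(x)$ and $S_h:=\Phi_h(S\times I)$. The shell is held by rigid grips. They are described by an open, possibly empty set $D\subset\Sigma$, with smooth boundary transversal to $\partial S$, and by a map $g\in C^\infty(\R^3;\R^3)$ with $e(g)=0$ near $\overline{D\cap S}$. Different components of $D\cap S$ may move differently.

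We call $u\in GSBD^2(S_h)$ \emph{admissible} if $u=g$ on $S_h\cap\pi^{-1}(D)$. We define $\G^\beta_h$ by \eqref{e:G} on admissible maps and by $+\infty$ otherwise, and we set
\[
\E_h(u):=\frac1h\int_{S_h}|e(u)|^2\,\di y,\qquad \ell_h(u):=\frac1h\HH^2(J_u).
\]
We write $u_h\to u$ if $u_h\circ\Phi_h\to u$ in measure on $S\times I$, and all $\Gamma$-limits refer to this convergence. Maps on $S$ are regarded as maps on $S\times I$ that do not depend on $t$. For a symmetric form $F$ on $T_x\Sigma$ we put
\[
Q_x(F):=\min\{Q(E):\ E\in\mathbb M^{3\times3}_{sym},\ E\tau\cdot\tau=F(\tau,\tau)\text{ for all }\tau\in T_x\Sigma\}.
\]

We shall use two elementary facts.
\begin{itemize}
\item[(A)] If $A\subset B_r(x)$ and $|A|\ge cr^3$, every affine map $a$ satisfies $\sup_{B_r(x)}|a|^2+r^2|\nabla a|^2\le Cr^{-3}\int_A|a|^2$, with $C$ depending only on $c$.
\item[(B)] Let $c_h\in\RR$ and let $P\subset S$ have positive area. If $c_h$ converges in measure on $P$, or $c_h\circ\Phi_h$ converges in measure on $P\times I$, then $c_h$ converges in $\RR$.
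\end{itemize}
The second follows by normalizing $c_h$, since the zero set of a nonzero rigid motion is contained in a line.

\subsection{Some results on $GSBD$ and $SBV$}

\begin{theorem}[{\cite[Theorem~1.1]{CCS}}]\label{t:korn}
Let $\Omega\subset\R^3$ be a bounded connected Lipschitz open set. For every $u\in GSBD^2(\Omega)$ there are $Z\subset\Omega$ and $R\in\RR$ with
\[
|Z|\le C\,\HH^2(J_u)^{3/2},\qquad\int_{\Omega\setminus Z}|u-R|^2\le C(\operatorname{diam}\Omega)^2\int_\Omega|e(u)|^2 .
\]
The constant depends only on $\Omega$ up to similarities.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.1]{CC}}]\label{t:dens}
Let $\Omega$ be as above and $u\in GSBD^2(\Omega)$. There are $u_m\in SBV^2(\Omega;\R^3)$, with $J_{u_m}$ closed in $\Omega$ and $u_m\in W^{1,\infty}(\Omega\setminus J_{u_m};\R^3)$, such that $u_m\to u$ in measure, $e(u_m)\to e(u)$ in $L^2$, and $\HH^2(J_{u_m}\triangle J_u)\to0$.
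\end{theorem}

We call such maps $u_m$ \emph{regular}. In a $\Gamma$-liminf inequality we may replace $u_h$ by a regular map, at the price of satisfying the Dirichlet condition only up to an error that tends to zero in measure.

The next lemma is a form of the compactness up to piecewise constant maps found in \cite{CC2,Fr}. We include the short proof.

\begin{lemma}\label{l:comp}
Let $R_h\in SBV^2(S;\RR)$ with $\|\nabla R_h\|_{L^2}+\HH^1(J_{R_h})\le C$. Up to a subsequence, there are a Caccioppoli partition $(P_j)$ of $S$ into sets of positive area, elements $c^j_h\in\RR$ with $|c^i_h-c^j_h|\to\infty$ for $i\ne j$, and $R\in GSBV^2(S;\RR)$, such that $R_h-c_h^j\to R$ a.e.\ in $P_j$ and $\nabla R_h\rightharpoonup\nabla R$ in $L^2$.
\end{lemma}

\begin{proof}
For each component $f$ of $R_h$, the coarea formula gives levels $t_i\in(i,i+1)$, $i\in\mathbb Z$, with $\sum_i\HH^1(S\cap\partial^*\{f>t_i\}\setminus J_f)\le\int_S|\nabla f|$. Cutting at these levels, we obtain Caccioppoli partitions $(P^h_j)_j$ of bounded total perimeter, ordered by area, and constants $c_h^j$ with $|R_h-c^j_h|\le C$ on $P_j^h$. By \cite[Theorems~4.8 and~4.19]{AFP}, along a subsequence the partitions converge, and $R_h-\sum_jc^j_h\one_{P^h_j}$ converges a.e.\ to a map in $SBV^2$, with weak convergence of the gradients.

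We may assume that each difference $c^i_h-c^j_h$ converges or diverges. We merge the limit sets whose differences converge and keep one sequence of constants in each class. This changes the limit map by a piecewise constant one.
\end{proof}

\section{Approximation by fields of rigid motions}\label{s:app}

The construction of this section follows the scheme of Friesecke, James and M\"uller \cite{FJM}. For its use in the presence of cracks see \cite{Ha,Sc}. Given $u\in GSBD^2(S_h)$ and $x\in S$, we set
\[
\alpha(x)^2:=h^{-3}\int_{S_h\cap B_{16h}(x)}|e(u)|^2,\qquad\kappa(x):=h^{-2}\HH^2(J_u\cap B_{16h}(x)),
\]
and $S^\circ:=\{x\in S:\dist(x,\Sigma\setminus S)>10h\}$.

\begin{proposition}\label{p:app}
There are $\theta,C>0$ with the following property. For small $h$ and every $u\in GSBD^2(S_h)$ there exist an open set $G\subset S$, a set $Z\subset S_h$, and a field $R\in SBV^2(S;\RR)$, smooth in $G$ and zero outside $G$, such that, with $\ell:=\ell_h(u)$:
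\begin{enumerate}
\item $G$ contains $\{x\in S^\circ:\kappa(x)\le\theta\}$, the set $S\setminus G$ is covered by $C(1+\ell)/h$ closed balls of radius $2h$, and
\[
\HH^1(J_R\cap S^\circ)\le C\ell,\qquad \HH^1(J_R)+h^{-2}|Z|\le C(1+\ell);
\]
\item for every $x\in G$,
\[
|Z\cap B_{2h}(x)|\le C(\kappa(x)+h)h^3,\qquad\int_{S_h\cap B_{2h}(x)\setminus Z}|u-R(x)|^2\le Ch^5\alpha(x)^2;
\]
\item $\displaystyle\int_S\big(h^2|\nabla R|^2+|\nabla R[x]|^2\big)+h^{-3}\int_{S_h\cap\pi^{-1}(G)\setminus Z}|u-\hat R|^2\le C\E_h(u)$;
\item if $x\in S^\circ$ and $u$ is a rigid motion in $S_h\cap B_{16h}(x)$, then $R(x)$ is that motion.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(x_i)$ be a maximal $h$-separated subset of $\overline S$. Let $(\varphi_i)$ be a smooth partition of unity on $\overline S$, with $\varphi_i$ supported in $B_{2h}(x_i)$ and $|\nabla\varphi_i|\le C/h$. Put $h':=h-C_0h^2$, and let $C_i$ be the circular cylinder with center $x_i$, axis $n(x_i)$, height $h'$ and radius $6h'$. All these cylinders are similar. Call $i$ \emph{good} if $\dist(x_i,\Sigma\setminus S)>8h$ and $\HH^2(J_u\cap C_i)\le\theta h^2$.

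In $B_{8h}(x_i)$ the signed distance from $\Sigma$ equals $(y-x_i)\cdot n(x_i)+O(h^2)$. Hence, if $C_0$ is large and $i$ is good, $C_i\subset S_h$ and the set $Z_i':=S_h\cap B_{5h}(x_i)\setminus C_i$ has volume at most $Ch^4$. For good $i$, Theorem~\ref{t:korn} gives $Z_i\subset C_i$ and $R_i\in\RR$ with
\begin{equation}\label{e:loc}
|Z_i|\le Ch\,\HH^2(J_u\cap C_i),\qquad\int_{C_i\setminus Z_i}|u-R_i|^2\le Ch^2\int_{C_i}|e(u)|^2 .
\end{equation}
We define
\[
G:=S\setminus\bigcup_{i\text{ not good}}\overline{B_{2h}(x_i)},\qquad Z:=\bigcup_{i\text{ good}}(Z_i\cup Z_i'),\qquad R:=\one_G\sum_{i\text{ good}}\varphi_iR_i .
\]
At most $C/h$ indices violate the first condition for being good, and at most $C\ell/(\theta h)$ violate the second. This gives (1). Property (4) and the first estimate in (2) follow from \eqref{e:loc}.

We also have $|Z\cap B_{2h}(x)|\le C(\theta+h)h^3$. We fix $\theta$ so small that $|S_h\cap B_{2h}(x)\setminus Z|\ge ch^3$ for $x\in G$. If $x\in G$ lies in the supports of $\varphi_i$ and $\varphi_j$, then \eqref{e:loc} and (A) yield
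\[
h|R_i-R_j|+\sup_{y\in B_{2h}(x)}|(R_i-R_j)[y]|\le Ch\,\alpha(x).
\]
This proves the second estimate in (2). Since $\nabla R=\sum_i(R_i-R_j)\nabla\varphi_i$, it also gives $h|\nabla R|+|\nabla R[x]|\le C\alpha$ in $G$. Now (3) follows from $\int_S\alpha^2\le C\E_h(u)$ and from summing \eqref{e:loc}.
\end{proof}

For a sequence $u_h$ we denote these objects by $G_h$, $Z_h$, $R_h$, $\alpha_h$, $\kappa_h$, and the rotation vector of $R_h$ by $\omega_h$.

\begin{corollary}\label{c:t}
If $\E_h(u_h)+\ell_h(u_h)\le C$ and $u_h\to u$, then $u$ does not depend on $t$.
\end{corollary}

\begin{proof}
By (1) and (3), along a subsequence
\[
R_h(x)[x]+t\,h\omega_h(x)\times n(x)\to u(x,t)\qquad\text{a.e.\ in }S\times I .
\]
The left-hand side is affine in $t$, so $R_h(x)[x]$ converges a.e.\ and $hR_h(x)[x]\to0$. We apply Lemma~\ref{l:comp} to $hR_h$. By (B) every sequence $c^j_h$ converges. So there is only one piece, and $hR_h\to T\in GSBV^2(S;\RR)$ with weak convergence of the gradients. We have $T(x)[x]=0$, and $\nabla T[x]=0$ by (3). Differentiating the first identity, we see that the rotation vector $\omega$ of $T$ satisfies $\omega\times\tau=0$ for all tangent $\tau$. Hence $h\omega_h\to0$.
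\end{proof}

\section{The membrane limit}\label{s:mem}

\subsection{Assumptions on the surface and the limit functional}

\begin{definition}[Surfaces of type $k$]\label{d:type}
Let $k\in\{0,1,2\}$. We say that $S$ is of \emph{type $k$} if $\Sigma$ carries $k$ smooth, pointwise linearly independent unit tangent fields $\tau_i$ whose integral curves are straight, and a.e.\ point of $S$ has a neighborhood where one of the following holds:
\begin{itemize}
\item[(E)] $K>0$;
\item[(H)] $K<0$, and each of the two families of asymptotic curves either consists of integral curves of some $\tau_i$ or has nowhere vanishing curvature;
\item[(P)] $K=0$, $b\neq0$, and $k=1$.
\end{itemize}
\end{definition}

\begin{remark}
Every surface with $K>0$ is of type $0$. So is every real-analytic surface with no ruled open subset. Indeed, neither $K$ nor the curvature of a family of asymptotic curves can then vanish on an open set, so their zero sets are negligible. In the same way, a connected nonplanar analytic surface with an analytic field of rulings is of type $1$, unless it is doubly ruled. In that case it lies in a hyperboloid of one sheet or in a hyperbolic paraboloid, and it is of type $2$. For planar $S$ we refer to \cite{ATp,BH}.
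\end{remark}

A chart $X\colon B\to\Sigma$ is always defined on a rectangle $B$ and smooth up to the boundary, and we identify points with their coordinates. We call it \emph{adapted} if $\partial_iX$ is a positive multiple of $\tau_i$ for $i\le k$.

\begin{definition}[The space $\mathcal V(S)$]
A measurable map $u\colon S\to\R^3$ belongs to $\mathcal V(S)$ if the following holds for every $i\le k$.
\begin{enumerate}
\item The function $u\cdot\tau_i$ is in $SBV_{loc}$ along a.e.\ integral line of $\tau_i$, and its approximate derivative $\epsilon_i(u):=\partial_{\tau_i}(u\cdot\tau_i)$ is in $L^2(S)$.
\item The measure $\mu_i(u)$, given in adapted charts by
\[
\mu_i(u):=\frac{|\partial_1X\times\partial_2X|}{|\partial_iX|}\,N_i,
\]
is finite on $S$. Here $N_1(A)$ is the integral in $x_2$ of the number of jump points of $(u\cdot\tau_1)(\cdot,x_2)$ lying in $A$, and $N_2$ is defined symmetrically.
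\end{enumerate}
\end{definition}

The measures $\mu_i(u)$ do not depend on the chart. For $u\in SBV^2(S;\R^3)$ we have $\epsilon_i(u)=\gamma(u)(\tau_i,\tau_i)$, and $\mu_i(u)$ is the length measure on $J_{u\cdot\tau_i}$ with density $|\nu_u\cdot\tau_i|$. For $\epsilon\in\R^k$ and $m\in[0,\infty)^k$ we set
\begin{align*}
W(x,\epsilon)&:=\min\{Q(E):\ E\tau_i(x)\cdot\tau_i(x)=\epsilon_i\text{ for }i\le k\},\\
\phi(x,m)&:=\min\{|\nu|:\ \nu\in\R^3,\ |\nu\cdot\tau_i(x)|\ge m_i\text{ for }i\le k\}.
\end{align*}
The function $\phi(x,\cdot)$ is nondecreasing and positively $1$-homogeneous. It is also convex, because the absolute values can be dropped once the signs are chosen so that $\tau_1(x)\cdot\tau_2(x)\ge0$. With the usual meaning of a $1$-homogeneous function of a measure, we define
\[
\G_{\rm mem}(u):=\int_SW(x,\epsilon(u))+\int_S\phi(x,\mu(u))\qquad\text{if $u\in\mathcal V(S)$ and $u=g$ on $D\cap S$,}
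\]
and $\G_{\rm mem}:=+\infty$ on all other measurable maps on $S\times I$. For $k=1$ the second term is $\mu_1(u)(S)$. For $k=0$ both terms vanish, and $\mathcal V(S)$ contains every measurable map on $S$.

\begin{theorem}[Membrane limit]\label{t:mem}
If $S$ is of type $k$, then $\G^0_h$ $\Gamma$-converges to $\G_{\rm mem}$. In particular, if $k=0$, then $\inf\G_h^0\to0$ for every choice of $D$ and $g$.
\end{theorem}

The upper bound requires two lemmas.

\subsection{Strains released by small holes}
We call a field $f$ of symmetric forms on $S$ \emph{neutral} if $f(\tau_i,\tau_i)=0$ for $i\le k$.

\begin{lemma}\label{l:holes}
Let $S$ be of type $k$, let $O\subset S$ be open, and let $f\in L^2$ be neutral and vanish outside $O$. For every $\eta>0$ there are $w\in C_c^\infty(O;\R^3)$ and a finite union $H\subset O$ of closed coordinate squares such that
\begin{gather}
\|\gamma(w)-f\|_{L^2(S\setminus H)}+\HH^1(\partial H)+|H|<\eta,\label{e:h1}\\
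\int_S|w|\wedge1<\eta.\label{e:h2}
\end{gather}
\end{lemma}

\begin{proof}
The fields $f$ for which the conclusion holds form a closed linear subspace of $L^2$. We may therefore assume that $f$ is smooth and compactly supported in an adapted chart contained in $O$, in which one of (E), (H), (P) holds. In case (H) we use asymptotic coordinates, and in case (P) we take $\partial_1X=\tau_1$.

\emph{Step 1: we obtain \eqref{e:h1}, with $H$ and the support of $w$ contained in any given neighborhood $O'$ of the support of $f$.} By a partition of unity we may suppose that $O'$ is a coordinate rectangle. Let $H_m$ be the union of those closed squares of side $8^{-m}$ centered on $2^{-m}\mathbb Z^2$ that are contained in $O'$. Then $\HH^1(\partial H_m)+|H_m|\to0$.

Let $\sigma_m$ be the orthogonal projection of $f$ onto the space of fields in $L^2(O')$ that vanish on $H_m$ and are orthogonal to $\gamma(w)$ for all $w\in C^\infty_c(O';\R^3)$. Then
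\[
\inf_w\|\gamma(w)-f\|^2_{L^2(O'\setminus H_m)}=\|\sigma_m\|^2_{L^2}=\langle\sigma_m,f\rangle_{L^2}.
\]
It suffices to show that every weak limit point $\sigma$ of $(\sigma_m)$ is a.e.\ a linear combination of the $\tau_i\otimes\tau_i$, for then $\langle\sigma,f\rangle=0$. Note that, for large $m$, the field $\sigma_m$ vanishes near any given dyadic point of $O'$.

Let $\sigma_m^{ij}$ be the contravariant components of $\sigma_m$, multiplied by the area element. The orthogonality condition reads $\partial_i(\sigma_m^{ij}\partial_jX)=0$, that is,
\begin{equation}\label{e:eq}
\sigma_m^{ij}b_{ij}=0,\qquad\partial_i\sigma_m^{il}+\Gamma^l_{ij}\sigma_m^{ij}=0\quad(l=1,2).
\end{equation}

In case (E), $\sigma_m$ takes values in $b^\perp$ and solves the elliptic system $\LL^*\sigma_m=0$. By interior estimates the convergence to $\sigma$ is locally uniform. So $\sigma$ is continuous and vanishes at all dyadic points, and hence $\sigma=0$.

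In case (H) we have $b_{11}=b_{22}=0\ne b_{12}$. Thus $\sigma_m^{12}=0$, and $p_m:=\sigma_m^{11}$ and $q_m:=\sigma_m^{22}$ solve
\[
\partial_1p_m+\Gamma^1_{11}p_m+\Gamma^1_{22}q_m=0,\qquad\partial_2q_m+\Gamma^2_{22}q_m+\Gamma^2_{11}p_m=0 .
\]
Choose a smooth $a>0$ with $\partial_1a=\Gamma^1_{11}a$, fix dyadic numbers $s<s'$, and set
\[
F_m(r):=\int_s^{s'}(a\,\Gamma^1_{22}\,q_m)(x_1,r)\,\di x_1 .
\]
By the second equation $F_m$ is bounded in $H^1$, so it converges uniformly along our subsequence. By the first, $F_m(r)=(ap_m)(s,r)-(ap_m)(s',r)$ for a.e.\ $r$. Hence $F_m$ vanishes near any given dyadic $r$ for large $m$, and its limit is zero. As $s$ and $s'$ are arbitrary, $\Gamma^1_{22}\sigma^{22}=0$. Now $\partial_{22}X=\Gamma^1_{22}\partial_1X+\Gamma^2_{22}\partial_2X$, so $\Gamma_{22}^1\ne0$ wherever the $x_2$-lines have nonzero curvature. Therefore $\sigma^{22}=0$ unless these lines are integral curves of some $\tau_i$. The same argument applies to $\sigma^{11}$.

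In case (P) we have $\partial_{11}X=0$ and $b_{11}=b_{12}=0\neq b_{22}$. Thus $\sigma_m^{22}=0$, and $p_m:=\sigma_m^{11}$ and $q_m:=\sigma_m^{12}$ solve
\[
\partial_1q_m+2\Gamma^2_{12}q_m=0,\qquad\partial_1p_m+\partial_2q_m+2\Gamma^1_{12}q_m=0 .
\]
The first equation gives $q_m=a(x)F_m(x_2)$ with a fixed smooth $a>0$. Integrating the second against a nonnegative bump function of $x_1$ shows that $F_m$ is bounded in $H^1$. Again $F_m$ vanishes at each dyadic point for large $m$. Hence $\sigma^{12}=0$, and only $\sigma^{11}$ remains.

\emph{Step 2: smallness in measure.} By linearity we may assume that
\[
f(\tau,\tau)=\di x_j(\tau)\,V\cdot\tau
\]
for one coordinate $x_j$ and a smooth compactly supported tangent field $V$. Indeed, for $k=0$ every $f$ is a sum of two such fields, while for $k\geq1$ the condition $f(\tau_1,\tau_1)=0$ gives this form with $j=2$.

Let $\chi$ be a smooth $1$-periodic function with $\chi'=1$ outside an interval of length $\eta'$ in each period, and set $w_0:=\delta\chi(x_j/\delta)V$. As $\delta\to0$, we have $w_0\to0$ and $\gamma(w_0)-\chi'(x_j/\delta)f\to0$ uniformly. For a fixed small $\delta$, the field $(1-\chi'(x_j/\delta))f$ is smooth and neutral, and it is supported in an open set $O'$ of area at most $C\eta'$. Let $w_1$ and $H$ be given by Step~1 for this field and this set. If $\eta'$, then $\delta$, then the error in Step~1 are small enough, $w:=w_0+w_1$ satisfies \eqref{e:h1} and \eqref{e:h2}.
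\end{proof}

\subsection{A density result in $\mathcal V(S)$}

\begin{lemma}\label{l:dens}
If $\G_{\rm mem}(u)<\infty$, there are $U_m\in SBV^2(S;\R^3)$, equal to $g$ on $D\cap S$, such that $U_m\to u$ in measure, $\epsilon(U_m)\to\epsilon(u)$ in $L^2$, and $\limsup_m\HH^1(J_{U_m})\le\int_S\phi(x,\mu(u))$.
\end{lemma}

\begin{proof}
Write $u-g=\sum_iz_i\tau_i^*+u^\perp$, where $(\tau_i^*)$ is the dual basis in the span of the $\tau_i$ and $u^\perp$ is orthogonal to this span. We can approximate $u^\perp$ in measure by smooth fields that are orthogonal to the $\tau_i$ and vanish on $D$, and these do not contribute to $\epsilon$. It remains to approximate $z=(z_i)$ in measure by $SBV^2$ maps vanishing on $D$, with convergence of $\partial_{\tau_i}z_i$ in $L^2$ and with the stated bound on the jump set. By truncation we may assume that $z$ is bounded.

\emph{Step 1: localization.} In an adapted chart, writing $\nu=n\times DX\,d$ with $d\in\R^2$ gives
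\[
\Lambda:=\phi(x,\mu)=\tilde\phi(x,N),\qquad\tilde\phi(x,m):=\min\{|DX(x)d|:\ |d_2|\ge m_1,\ |d_1|\ge m_2\}.
\]
If $k=1$ we put $z_2=0$ and $N_2=0$. Fix $\eta>0$, and cover $\overline S$ by finitely many adapted charts, so small that each has two properties. First, the norms $|DX(x)\,\cdot\,|$ are within a factor $1+\eta$ of a fixed Euclidean norm $\|\cdot\|$. Second, some constant coordinate vector $v$ points strictly out of $S$ along $\partial S$ and strictly out of $D$ along $\partial D$. This is possible by transversality.

Choose disjoint compact subsets of the charts that carry almost all of $\Lambda$, and a subordinate smooth partition of unity $(\psi_j)$ with $\psi_j=1$ on the $j$-th of these sets. In this way we obtain $\sum_j\Lambda(\{\psi_j\ne0\})\le\Lambda(S)+\eta$. Since $\eta$ is arbitrary, it is enough to treat each $\psi_jz$ separately.

We translate $\psi_jz$ in coordinates by a small positive multiple of $v$. The result is defined near $\overline S$ and vanishes near $\overline D\cap\overline S$. We multiply it by a cut-off function equal to $1$ on $\overline S$, and call it $z$ again. Now $z$ is defined on the whole rectangle and has compact support in an open set $O$ disjoint from $D\cap S$. Let $\phi_0$ be defined as $\tilde\phi$, with the norm $\|\cdot\|$. The last two operations do not increase $\int\phi_0(N)$. We must find approximations supported in $O$ whose jump sets have $\|\cdot\|$-length at most $\int\phi_0(N)+o(1)$.

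\emph{Step 2: discretization.} Fix a grid of half-open squares $q$ of small side $\varrho$. For a function $f$ in $L^p(\R)$ with values in a Banach space, $p<\infty$, the step functions $r\mapsto f(a+\delta\lfloor(r-a)/\delta\rfloor)$ converge to $f$ in $L^p$ as $\delta\to0$, on average over $a\in(0,\delta)$. We apply this simultaneously to $z_1(\cdot,r)$ and $\partial_1z_1(\cdot,r)$, with $p=2$, and to the number of jumps of $z_1(\cdot,r)$ in each column of the grid, with $p=1$. We do the same for $z_2$ with the variables exchanged.

So, up to arbitrarily small errors in $z_i$, $\partial_iz_i$ and all $N_i(q)$, we may assume that $z_1$ is a finite sum of terms $\one_A(x_2)\zeta(x_1)$, with disjoint intervals $A$ and piecewise $H^1$ functions $\zeta$, and similarly for $z_2$.

\emph{Step 3: matching the jumps.} In a square $q$, the jumps of $z_1$ along the $x_1$-lines occur on finitely many vertical segments of total length $m_1:=N_1(q)$. Those of $z_2$ along the $x_2$-lines occur on horizontal segments of total length $m_2:=N_2(q)$. Let $d$ be optimal for $\phi_0(m_1,m_2)$. We subdivide the two families into the same number of segments $\{s_l\}\times A_l$ and $A_l'\times\{r_l\}$, with
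\[
|A_l|=t_lm_1,\qquad|A_l'|=t_lm_2,\qquad\sum_lt_l=1,\qquad t_l|d|\le\varrho .
\]
If one family is empty, we use points of $q$ in its place. Let $\Gamma_l$ be the translate of the segment $[0,t_ld]$ that has the same center as $A_l'\times A_l$.

Since $t_l|d_2|\ge|A_l|$, the horizontal line at any height $x_2\in A_l$ meets $\Gamma_l$ at a point $(\bar s_l(x_2),x_2)$. If $c_l$ is the jump of $z_1$ across $\{s_l\}\times A_l$, we add to $z_1$ the function
\[
c_l\,\one_{A_l}(x_2)\big(\one_{\{x_1>\bar s_l(x_2)\}}-\one_{\{x_1>s_l\}}\big).
\]
This moves the jump to $\Gamma_l$ and leaves $\partial_1z_1$ unchanged. We do this for all $l$ and $q$, and we move the jumps of $z_2$ to the same segments. In total, $z$ changes on a set of area at most $C\varrho\sum_q|N(q)|$, within distance $C\varrho$ of its support.

Finally, we multiply $z_1$ by a smooth function of $x_2$ with values in $[0,1]$ that vanishes near the endpoints of all the intervals $A$ and $A_l$ and equals $1$ outside a set of small measure. We treat $z_2$ in the same way. Then $z\in SBV^2$, and $J_z$ is contained in the union of the segments $\Gamma_l$. Their total $\|\cdot\|$-length is $\sum_q\phi_0(N(q))$, which is at most $\int\phi_0(N)+o(1)$ by Jensen's inequality. We conclude by letting $\varrho\to0$.
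\end{proof}

\subsection{Proof of the $\Gamma$-convergence}

\begin{proof}[Proof of Theorem~\ref{t:mem}]
\emph{Upper bound.} Let $\G''$ be the $\Gamma$-limsup, which is lower semicontinuous. Take $U\in SBV^2(S;\R^3)$ with $U=g$ on $D\cap S$. The map $u_h(x+sn):=U(x)+s\,d(x)$ is admissible whenever $d-\nabla g\,n\in C^\infty_c(S\setminus\overline D;\R^3)$. We have $\ell_h(u_h)\to\HH^1(J_U)$ and $e(u_h)\circ\Phi_h\to\sym(\nabla U+d\otimes n)$ in $L^2$. Approximating the optimal $d$ in $L^2$, we get
\begin{equation}\label{e:up}
\G''(U)\le\int_SQ_x(\gamma(U))+\HH^1(J_U).
\end{equation}

Let $F(x)$ minimize $Q_x$ among the forms with $F(\tau_i,\tau_i)=\epsilon_i(U)$ for $i\le k$, so that $Q_x(F)=W(x,\epsilon(U))$. Then $f:=F-\gamma(U)$ is in $L^2$, is neutral, and vanishes on $D$. We take $w$ and $H$ from Lemma~\ref{l:holes} with $O=S\setminus\overline D$, apply \eqref{e:up} to $(U+w)\one_{S\setminus H}$, and let $\eta\to0$. This gives
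\[
\G''(U)\le\int_SW(x,\epsilon(U))+\HH^1(J_U).
\]
Lemma~\ref{l:dens} now yields $\G''\le\G_{\rm mem}$.

\emph{Lower bound.} Let $u_h\to u$ with $\G_h^0(u_h)$ convergent to a finite limit. By Corollary~\ref{c:t}, $u$ is a map on $S$, and clearly $u=g$ on $D\cap S$. This settles the case $k=0$. For $k\ge1$ we may assume that the $u_h$ are regular and that $e(u_h)\circ\Phi_h\rightharpoonup F$ in $L^2(S\times I)$. We may also assume that the measures $A\mapsto h^{-1}\HH^2(J_{u_h}\cap\pi^{-1}(A))$ converge weakly$^*$ to a measure $\Lambda$ on $\overline S$. Then
\begin{equation}\label{e:low}
\lim_h\G^0_h(u_h)\ge\int_{S\times I}Q(F)+\Lambda(S).
\end{equation}

Fix $x_0\in S$ and a small $\eta>0$. Put $n_0:=n(x_0)$, and let $O\Subset S$ be an adapted chart around $x_0$ in which $n\cdot n_0>1-\eta$. On $O\times(1-\eta)I$ we define $\Theta_h(x,t):=x+htn_0$. The maps $\Phi_h^{-1}\circ\Theta_h$ converge in $C^1$ to $(x,t)\mapsto(x,t\,n(x)\cdot n_0)$. Hence $\Theta_h$ takes values in $S_h$ for small $h$, $u_h\circ\Theta_h\to u$ in measure, and $e(u_h)\circ\Theta_h\rightharpoonup F(x,t\,n\cdot n_0)$.

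Unlike $\Phi_h$, the map $\Theta_h(\cdot,t)$ sends rulings to straight segments. Along a.e.\ such segment of the $i$-th family, $u_h\cdot\tau_i$ is locally Lipschitz away from $J_{u_h}$, with derivative $\epsilon_{i,h}:=(e(u_h)\circ\Theta_h)\tau_i\cdot\tau_i$. By the area formula, for $\psi\ge0$ on $O$,
\[
\iint\sum_{x_1:\,\Theta_h(x,t)\in J_{u_h}}\psi\,\frac{|\partial_1X\times\partial_2X|}{|\partial_1X|}\,n\cdot n_0\ \di x_2\,\di t=\frac1h\int_{J_{u_h}\cap\operatorname{Im}\Theta_h}\psi\,|\nu_{u_h}\cdot\tau_1|\,\di\HH^2,
\]
where $\psi$ and $\tau_1$ are transported by $\Theta_h$. The same holds for $i=2$.

In one dimension, a limit in measure of functions with boundedly many jumps and with derivatives bounded in $L^2$ is piecewise $H^1$. Moreover, the derivatives converge weakly and every jump point of the limit is a limit of jump points. We apply this on each segment and use Fatou's lemma. It follows that $u\cdot\tau_i$ is piecewise $H^1$ on a.e.\ ruling in $O$, and that
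\begin{align}
\|\epsilon_i(u)-\varphi\|_{L^2}&\le\liminf_h\|\epsilon_{i,h}-\varphi\|_{L^2},\label{e:l1}\\
(1-\eta)^2\int_O\psi\,\di\mu_i(u)&\le\liminf_h\frac1h\int_{J_{u_h}\cap\operatorname{Im}\Theta_h}\psi\,|\nu_{u_h}\cdot\tau_i|\,\di\HH^2\label{e:l2}
\end{align}
for all $\varphi\in L^2(O\times(1-\eta)I)$ and all nonnegative $\psi\in C_c(O)$.

Expanding the squares in \eqref{e:l1} and taking large multiples of $\varphi$, we see that the weak limit of $\epsilon_{i,h}$ is $\epsilon_i(u)$. As $x_0$ and $\eta$ are arbitrary, $F\tau_i\cdot\tau_i=\epsilon_i(u)$ a.e.\ in $S\times I$. Therefore $\epsilon(u)\in L^2(S)$ and $Q(F)\ge W(x,\epsilon(u))$.

The function $\phi(x_0,\cdot)$ is the supremum of the linear functions $m\mapsto\lambda\cdot m$, $\lambda\in[0,\infty)^k$, that lie below it. For such $\lambda$ we have $\sum_i\lambda_i|\nu\cdot\tau_i(x_0)|\le|\nu|$ for all $\nu\in\R^3$. If $O$ is small, the same inequality holds throughout $O$ with $(1-\eta)\lambda$ in place of $\lambda$. Then \eqref{e:l2} gives $(1-\eta)^3\lambda\cdot\mu(u)\le\Lambda$ in $O$. Differentiating with respect to $\sum_i\mu_i(u)$, we obtain $\phi(x,\mu(u))\le\Lambda$ on $S$. Since $\phi(x,m)\ge\max_im_i$, we have $u\in\mathcal V(S)$, and \eqref{e:low} concludes the proof.
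\end{proof}

\begin{remark}
The proof also shows that $\G_{\rm mem}$ is the lower semicontinuous envelope of the formal energy \eqref{e:formal}, defined on the maps in $SBV^2(S;\R^3)$ that equal $g$ on $D\cap S$. On a surface of type $0$, the infimum of \eqref{e:formal} is therefore zero for every $g$.
\end{remark}

\section{The minimal energy of an elliptic shell}\label{s:scal}

Throughout this section we assume that
\begin{equation}\label{e:hyp}
K>0\text{ on }\overline S,\qquad\partial S\subset D,\qquad g\text{ is not a single rigid motion on }D\cap S .
\end{equation}
Closed surfaces are allowed.

\begin{theorem}[Scaling law]\label{t:scal}
Assume \eqref{e:hyp}. There are $c,\ell_0,h_0>0$ such that, for $h<h_0$, every admissible $u$ with $\ell_h(u)\le\ell_0$ satisfies
\begin{equation}\label{e:key}
\E_h(u)\ge c\,\frac{h^2}{h^2+\ell_h(u)^6}.
\end{equation}
Moreover, for every $\beta<2$ and $\eta>0$ there is $C_{\beta,\eta}$ such that, for small $h$,
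\begin{equation}\label{e:scal}
c\,h^{p}\le\inf\G^\beta_h\le C_{\beta,\eta}\,h^{p-\eta},\qquad p:=\max\Big\{-\beta,\frac{2-\beta}7\Big\}.
\end{equation}
\end{theorem}

By \eqref{e:key}, the least energy of an uncracked shell is of order $h^{-\beta}$. This is the order of $\inf\G_h^\beta$ exactly when $\beta\le-\frac13$. Before the proof we record that the uncracked membrane is stiff even in $L^1$. We fix an open set $D'$ with $\partial S\subset D'\Subset D$, such that $g$ is not a single rigid motion on $D'\cap S$.

\begin{lemma}\label{l:L1}
There is $c>0$ such that $\|\gamma(U)\|_{L^1(S)}\ge c$ for every $U\in C^\infty(\overline S;\R^3)$ with $U=g$ on $D'\cap S$.
\end{lemma}

\begin{proof}
Suppose that $\gamma(U_m)\to0$ in $L^1$, and hence in $H^{-2}$. The fields $w_m:=(U_m-g)_{\rm tan}$ are supported in the compact set $\overline S\setminus D'\subset S$, and $\LL w_m\to-\LL g_{\rm tan}$ in $H^{-2}$. On fields supported in this set we have the elliptic estimate
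\[
\|w\|_{H^{-1}}\le C(\|\LL w\|_{H^{-2}}+\|w\|_{H^{-2}}),
\]
so $\LL$ has closed range. Thus $\LL w=-\LL g_{\rm tan}$ for some $w$ supported in $\overline S\setminus D'$, and $w$ is smooth.

Since $\gamma(g+w)=\psi b$ for a smooth $\psi$ that vanishes on $D'\cap S$, the map $U:=g+w+\psi n$ satisfies $\gamma(U)=0$ and equals $g$ on $D'\cap S$. Let $R\in\RR$ coincide with $g$ on an open subset of $D'\cap S$. Then $(U-R)_{\rm tan}$ lies in the kernel of $\LL$ and vanishes on that subset. Solutions of a smooth first order elliptic system of two real equations in the plane have the unique continuation property \cite{Ca,Ve}. Hence $(U-R)_{\rm tan}=0$ in $S$. As $b\ne0$, this forces $U=R$, contrary to the choice of $D'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:scal}]
We first prove \eqref{e:key}. To do so we build from $u$ a smooth map $U$ to which Lemma~\ref{l:L1} applies.

\emph{Step 1: a length scale adapted to the crack.} Let $\ell:=\ell_h(u)$, and let $R$ be given by Proposition~\ref{p:app}. By property (4), in the part of $S^\circ$ lying in a fixed neighborhood of $\overline{D'}$, the field $R$ is the rigid motion that locally represents $g$. We redefine $R$ in the same way on $S\setminus S^\circ$, and extend it in the same way to a fixed neighborhood of $\overline S$ in $\Sigma$. Then $\HH^1(J_R)\le C\ell$, and the bounds on $\nabla R$ in (3) remain true.

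Let $\theta_1>0$ be a small constant, to be chosen in Step~2. We call a ball $B_r(y)$ with $y\in\overline S$ \emph{heavy} if $\HH^1(J_R\cap B_r(y))>\theta_1r$, and we set
\[
\delta(x):=\max\Big\{h,\ \sup_{B_r(y)\text{ heavy}}\Big(r-\frac{|x-y|}{100}\Big)\Big\}.
\]
This function is $\frac1{100}$-Lipschitz, and $B_{20\delta(x)}(x)$ is not heavy. Also $\delta\le\max\{h,C\ell/\theta_1\}$, which is as small as we wish if $h_0$ and $\ell_0$ are small. The set $\{\delta>h\}$ is covered by the balls $B_{100r}(y)$ with $B_r(y)$ heavy. The radii in any disjoint subfamily add up to at most $C\ell/\theta_1$. By Vitali's lemma, $|S\cap\{\delta>h\}|\le C\ell^2$, where from now on $C$ may depend on $\theta_1$. Hence $\int_S\delta^4\le C(h^4+\ell^6)$.

Choose $x_i\in\overline S$ such that, with $\delta_i:=\delta(x_i)$, the balls $B_{\delta_i}(x_i)$ cover $\overline S$ and the balls $B_{\delta_i/5}(x_i)$ are disjoint. The sets $A_i:=\Sigma\cap B_{20\delta_i}(x_i)$ have bounded overlap, and
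\begin{equation}\label{e:sum}
\sum_i\delta_i^2\le C,\qquad\sum_i\delta_i^6\le C(h^4+\ell^6).
\end{equation}
Let $(\varphi_i)$ be a smooth partition of unity on $\overline S$, with $\varphi_i$ supported in $B_{2\delta_i}(x_i)$ and $|\nabla\varphi_i|\le C/\delta_i$.

\emph{Step 2: Korn's inequality on flat ellipsoids.} The constants in this step do not depend on $\theta_1$. Let $L_i$ be the symmetric matrix that multiplies $T_{x_i}\Sigma$ by $10\delta_i$ and $n(x_i)$ by $C_0\delta_i^2$, and put $E_i:=x_i+L_iB_1(0)$. If $C_0$ is large, then
\[
\{x+sn(x):x\in\Sigma\cap B_{4\delta_i}(x_i),\ |s|<2\delta_i^2\}\subset E_i\subset\{x+sn(x):x\in A_i,\ |s|<C\delta_i^2\}.
\]
Since the normal varies by $O(\delta_i)$ on $A_i$, we have
\begin{equation}\label{e:L}
|L_i^{-1}\tau|\le C/\delta_i\qquad\text{for unit vectors $\tau$ tangent to $\Sigma$ at a point of $A_i$.}
\end{equation}
Call $i$ and $j$ \emph{neighbors} if the supports of $\varphi_i$ and $\varphi_j$ meet in $\overline S$. In this case $|L_iL_j^{-1}|\le C$, for the same reason, and $|E_i\cap E_j|\ge c(|E_i|+|E_j|)$.

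By \eqref{e:hat}, the mean $m_i^2$ of $|e(\hat R)|^2$ over $E_i$ satisfies
\begin{equation}\label{e:mi}
\delta_i^2m_i^2\le C\int_{A_i}\big(|\nabla R[x]|^2+\delta_i^4|\nabla R|^2\big).
\end{equation}
On the unit ball we consider $v_i(z):=L_i\hat R(x_i+L_iz)$. Its strain is $L_ie(\hat R)L_i$, so $\|e(v_i)\|_{L^2}\le C\delta_i^2m_i$. Its jump set is contained in the image of $(J_R\cap A_i)\times(-C\delta_i^2,C\delta_i^2)$ under the map $(x,s)\mapsto L_i^{-1}(x+sn(x)-x_i)$. By \eqref{e:L} this map has Jacobian at most $C\delta_i^{-3}$. Since $\HH^1(J_R\cap A_i)\le20\theta_1\delta_i$, we get $\HH^2(J_{v_i})\le C\theta_1$.

The change of variables preserves rigid motions. So Theorem~\ref{t:korn} gives $T_i\in\RR$ and $Y_i\subset E_i$ with
\[
|Y_i|\le C\theta_1^{3/2}|E_i|,\qquad\int_{E_i\setminus Y_i}|L_i(\hat R-T_i)|^2\le C\delta_i^4m_i^2|E_i| .
\]
We fix $\theta_1$ so small that $Y_i\cup Y_j$ covers at most half of $E_i\cap E_j$ for all neighbors. By (A), applied in the variable $z$, we then have $|L_i(T_i-T_j)|\le C\delta_i^2(m_i+m_j)$ on $E_i$. Together with \eqref{e:L}, this gives
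\begin{equation}\label{e:T}
|(T_i-T_j)[x]\cdot\tau|\le C\delta_i(m_i+m_j)
\end{equation}
for $x\in\overline S$ in the supports of $\varphi_i$ and $\varphi_j$ and for unit $\tau\in T_x\Sigma$.

\emph{Step 3: the lower bounds.} Put $U(x):=\sum_i\varphi_i(x)T_i[x]$. It is smooth and equals $g$ on $D'\cap S$, because $T_i=\hat R$ whenever $\hat R$ is rigid on $E_i$. On the support of $\varphi_j$,
\[
\gamma(U)(\tau,\tau)=\sum_i\partial_\tau\varphi_i\,(T_i-T_j)[x]\cdot\tau .
\]
We use in turn Lemma~\ref{l:L1}, \eqref{e:T}, the Cauchy--Schwarz inequality with \eqref{e:mi} and \eqref{e:sum}, and Proposition~\ref{p:app}(3):
\begin{align*}
c\le\int_S|\gamma(U)|\le C\sum_i\delta_i^2m_i&\le C\|\nabla R[x]\|_{L^2}+C(h^2+\ell^3)\|\nabla R\|_{L^2}\\
&\le C\Big(1+\frac{\ell^3}h\Big)\E_h(u)^{1/2}.
\end{align*}
This is \eqref{e:key}. The lower bound in \eqref{e:scal} follows by considering three cases. If $\ell>\ell_0$, then $\G_h^\beta(u)\ge\ell_0$. If $\ell^6\le h^2$, then $\G_h^\beta(u)\ge ch^{-\beta}$. Otherwise $\G_h^\beta(u)\ge ch^{2-\beta}\ell^{-6}+\ell\ge ch^{(2-\beta)/7}$.

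\emph{Step 4: the upper bound.} The competitor $u=g$ gives $\inf\G_h^\beta\le Ch^{-\beta}$. For the other exponent we concentrate the strain of $g$ in small discs, which we then cut out.

The field $F:=\Pi\gamma(g)$ is smooth and has compact support in $O:=S\setminus\overline D$. Write it as a finite sum of smooth sections $F_j$ of $b^\perp$, each supported in a chart contained in $O$. Let $\chi\ge0$ be a standard mollifier in the plane. For $0<2r<\delta\ll1$ we set, in the $j$-th chart,
\[
\chi_j(x):=\frac{\delta^2}{r^2}\sum_{z\in\delta\mathbb Z^2}\chi\Big(\frac{x-z}r\Big),\qquad\text{and}\qquad\tilde F:=\sum_j\chi_jF_j .
\]
Then $\tilde F$ is supported in a union $H\subset O$ of coordinate discs with $\HH^1(\partial H)\le Cr\delta^{-2}$, and $\|\tilde F\|_{H^2}\le Cr^{-3}$. The function $\chi_j$ is $\delta$-periodic with mean $1$, and its Fourier coefficients have modulus at most $1$. So, for every integer $m\ge3$,
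\[
\|F-\tilde F\|_{H^{-m}}\le\sum_j\sum_{\xi\in\mathbb Z^2\setminus\{0\}}\|F_j\,e^{2\pi i\xi\cdot x/\delta}\|_{H^{-m}}\le C_m\delta^m .
\]

Let $P$ be a properly supported parametrix of $\LL$ on $O$ \cite[Section~18.1]{Ho}. It has order $-1$, and $\LL P-\mathrm{Id}$ is a properly supported smoothing operator. The tangent field $w:=P(F-\tilde F)$ is supported in a fixed compact subset of $O$, and
\[
\|w\|_{H^3}\le Cr^{-3},\qquad\|\LL w-(F-\tilde F)\|_{L^2}\le C_m\delta^m .
\]
Set $U:=g-w+\psi n$ with $\psi:=\langle\gamma(g-w),b\rangle/|b|^2$. Then $U=g$ on $D\cap S$ and $\gamma(U)=F-\LL w$. Hence
\[
\|\gamma(U)\|_{L^2(S\setminus H)}\le C_m\delta^m,\qquad\|U\|_{H^2}\le Cr^{-3}.
\]

Let $d$ be the tangent field defined by $d\cdot\tau=-\partial_\tau U\cdot n$, and put $u(x+sn):=\one_{S\setminus H}(x)(U(x)+s\,d(x))$. This extension reproduces rigid motions, so $u$ is admissible. Moreover $|e(u)|\le C(|\gamma(U)|+h|\nabla U|+h|\nabla^2U|)$ over $S\setminus H$. Therefore
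\[
\G_h^\beta(u)\le C_m\big(h^{-\beta}\delta^{2m}+h^{2-\beta}r^{-6}+r\delta^{-2}\big).
\]
For small $\eta$ we take $r=h^{(2-\beta)/7}$ and $\delta=h^{\eta/2}$, and then $m$ so large that the first term is negligible.
\end{proof}

\begin{corollary}
Assume \eqref{e:hyp} and $0\le\beta<2$. Then the $\Gamma$-limit of $\G_h^\beta$ is zero on the measurable maps $u\colon S\to\R^3$ with $u=g$ on $D\cap S$, and $+\infty$ otherwise.
\end{corollary}

\begin{proof}
The lower bound is Corollary~\ref{c:t}. Every $u$ as in the statement is a limit in measure of smooth maps $g_m$ that equal $g$ near $\overline{D\cap S}$ and are locally rigid outside compact sets of vanishing area. Repeat Step~4 with $g_m$ in place of $g$, taking for $O$ a small neighborhood of the support of $\gamma(g_m)$. The resulting maps have vanishing energy and converge to $g_m$ outside $O$. A diagonal argument concludes the proof.
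\end{proof}

\section{The flexural limit}\label{s:flex}

In this section $S$ is arbitrary.

\begin{definition}[Bendings with cracks and hinges]
A map $u\colon S\to\R^3$ belongs to $\mathcal B(S)$ if $u(x)=R(x)[x]$ for some $R\in GSBV^2(S;\RR)$ with $\nabla R[x]=0$ a.e.
\end{definition}

For such $u$ we have $\partial_\tau u=\omega\times\tau$. So $\gamma(u)=0$, and $R=R_u$ is determined by $u$. The set $J_{R_u}$ contains both the cracks, where $u$ jumps, and the hinges, where only $\omega$ jumps. The linearized change of curvature is the symmetric form given by $\rho(u)(\tau,\tau):=(\partial_\tau\omega\times n)\cdot\tau$. We define
\[
\G_{\rm flex}(u):=\frac1{12}\int_SQ_x(\rho(u))+\HH^1(J_{R_u})\qquad\text{if $u\in\mathcal B(S)$ and $u=g$ on $D\cap S$,}
\]
and $\G_{\rm flex}:=+\infty$ otherwise.

\begin{theorem}[Flexural limit]\label{t:flex}
The functionals $\G_h^2$ $\Gamma$-converge to $\G_{\rm flex}$, and $\inf\G^2_h\to\min\G_{\rm flex}$. Moreover, let $\sup_h\G^2_h(u_h)<\infty$. Up to a subsequence, there are a Caccioppoli partition $(P_j)$ of $S$, motions $c^j_h\in\RR$, and $u\in\mathcal B(S)$ equal to $g$ on $D\cap S$, such that $(u_h-c_h^j)\circ\Phi_h\to u$ in measure on $P_j\times I$ and
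\begin{equation}\label{e:fl}
\frac1{12}\int_SQ_x(\rho(u))+\HH^1(\Gamma)\le\liminf_h\G_h^2(u_h),\qquad\Gamma:=J_{R_u}\cup\bigcup_j(S\cap\partial^*P_j).
\end{equation}
\end{theorem}

We prove the two parts of \eqref{e:fl} in two lemmas, in the following setting. The maps $u_h$ are regular, with $\E_h(u_h)\le Ch^2$ and $\ell_h(u_h)\le C$. By Proposition~\ref{p:app}, both $\nabla R_h$ and $h^{-1}\nabla R_h[x]$ are bounded in $L^2$. We let $P_j$, $c_h^j$ and $R$ be given by Lemma~\ref{l:comp}. Then $\nabla R[x]=0$, so $u(x):=R(x)[x]$ belongs to $\mathcal B(S)$.

\begin{lemma}\label{l:bulk}
We have $\displaystyle\liminf_hh^{-3}\int_{S_h}Q(e(u_h))\ge\frac1{12}\int_SQ_x(\rho(u))$.
\end{lemma}

\begin{proof}
We may assume that $F_h:=h^{-1}e(u_h)\circ\Phi_h\rightharpoonup F$ in $L^2(S\times I)$. It suffices to show that the restriction of $F$ to $T_x\Sigma$ has the form $F_0(x)+t\rho(u)$, since then $\int_IQ(F)\,\di t\ge\frac1{12}Q_x(\rho(u))$.

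Set $z_h:=h^{-2}(u_h-\hat R_h)\circ\Phi_h$ where $x\in G_h$ and $\Phi_h(x,t)\notin Z_h$, and $z_h:=0$ elsewhere. By Proposition~\ref{p:app}(3), $z_h$ is bounded in $L^2$. Fix a chart $X$ with image compactly contained in $S$ and a vector $\xi\in\R^2$. For $(x,t)$ in a compact subset of $B\times I$ we put
\[
y_0:=\Phi_h(x,t),\qquad y_1:=\Phi_h(x+h\xi,t),\qquad y_s:=(1-s)y_0+sy_1 .
\]
Then $\tau_h:=(y_1-y_0)/h$ converges uniformly to $\tau:=\partial_\xi X$. Since $y_s=\Phi_h(x+sh\xi,t)+O(h^2)$, we have
\[
\Psi_{h,s}(x,t):=\Phi_h^{-1}(y_s)=(x,t)+O(h),
\]
where both errors are in $C^1$ with respect to $(x,t,s)$.

The set $\Phi_h^{-1}(J_{u_h})$ has bounded area, and $\partial_s\Psi_{h,s}^{-1}=O(h)$. By the area formula, the set of $(x,t)$ for which the segment $[y_0,y_1]$ meets $J_{u_h}$ has measure $O(h)$. By Proposition~\ref{p:app}(1), so does the set where $y_0$ or $y_1$ lies in $Z_h$, or where $[x,x+h\xi]\not\subset G_h$. At almost every other point,
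\begin{align*}
\int_0^1(F_h\circ\Psi_{h,s})\tau_h\cdot\tau_h\,\di s&=h^{-2}\big(u_h(y_1)-u_h(y_0)\big)\cdot\tau_h\\
&=h^{-2}\big(R_h(x+h\xi)-R_h(x)\big)[y_0]\cdot\tau_h\\
&\qquad+\big(z_h(x+h\xi,t)-z_h(x,t)\big)\cdot\tau_h .
\end{align*}
Here we used that $T[y_1]\cdot\tau_h=T[y_0]\cdot\tau_h$ for every $T\in\RR$. The last term tends to zero weakly in $L^2$. The one before it equals
\[
\Big(\frac1h\int_0^1\partial_\xi R_h(x+sh\xi)[X(x)]\,\di s+t\int_0^1\partial_\xi\omega_h(x+sh\xi)\,\di s\times n(x)\Big)\cdot\tau_h .
\]
The first summand in the bracket does not depend on $t$ and is bounded in $L^2$. Let $p(x)$ be its weak limit along a subsequence. All terms are bounded in $L^2$ and the exceptional sets have vanishing measure, so we can pass to the limit. We find $F\tau\cdot\tau=p\cdot\tau+t\rho(u)(\tau,\tau)$, as required.
\end{proof}

\begin{lemma}\label{l:surf}
We have $\liminf_h\ell_h(u_h)\ge\HH^1(\Gamma)$.
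\end{lemma}

\begin{proof}
We may assume that the measures $A\mapsto h^{-1}\HH^2(J_{u_h}\cap\pi^{-1}(A))$ converge weakly$^*$ to a measure $\Lambda$ on $\overline S$. Fix a small $\eta>0$, a chart $X$ in $S$ with $|DX^TDX-\mathrm{Id}|\le\eta$, and a rectangle $V=V_1\times V_2$ compactly contained in it. We show that, for an absolute constant $C_1$,
\begin{equation}\label{e:goal}
(1-C_1\eta)\int_{V_2}\#\big(\Gamma\cap(V_1\times\{r\})\big)\,\di r\le\Lambda(\overline V).
\end{equation}
Since $V$ is arbitrary, the density of $\Lambda$ with respect to the length on the rectifiable set $\Gamma$ is then at least $(1-C\eta)|\nu\cdot e_1|$, where $\nu$ is the normal to $\Gamma$ in coordinates. Rotating the chart and letting $\eta\to0$ gives the lemma.

\emph{Step 1: reduction to one rod.} For $r\in V_2$, let $h^2m_h(r)$ be the area of the part of $J_{u_h}$ in the rod $\Phi_h(V_1\times(r+hI)\times I)$. Let $\Omega_h(r)$ be the set of points of $S_h$ within distance $20h$ of the curve $X(V_1\times\{r\})$, and put
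\[
M_h(r):=h^{-2}\HH^2(J_{u_h}\cap\Omega_h(r))+h^{-4}\int_{\Omega_h(r)}|e(u_h)|^2+\int_{V_1}|\partial_1R_h(s,r)|^2\,\di s .
\]
By Fubini's theorem, $\limsup_h\int_{V_2}m_h\le\Lambda(\overline V)$ and $\int_{V_2}M_h\le C$. We apply Fatou's lemma to $m_h$ plus a small multiple of $M_h$. So it suffices to prove, for a.e.\ $r$, that
\begin{equation}\label{e:rod}
(1-C_1\eta)\,\#\big(\Gamma\cap(V_1\times\{r\})\big)\le\liminf_hm_h(r)
\end{equation}
along every subsequence on which $M_h(r)$ is bounded. We pass to further subsequences freely.

By Proposition~\ref{p:app}, there is $\theta'\in(0,\theta]$ such that, for small $h$, the condition $\kappa_h(x)\le\theta'$ implies $x\in G_h$ and $|Z_h\cap B_{2h}(x)|\le\eta h^3$. The bound on $M_h(r)$ shows that $\{s\in V_1:\kappa_h(s,r)>\theta'\}$ is covered by boundedly many intervals of length $Ch$. After merging them, we obtain a fixed number of open intervals $(s_h,s_h')$ at mutual distance larger than $2h$. For each of them we may assume that $s_h$ converges and that $(s_h'-s_h)/h\to\lambda\in[1,\infty)$. We disregard those that converge to an endpoint of $V_1$.

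We call such an interval \emph{cut} if the portion of the rod over $(s_h-h,s'_h+h)$ contains crack area at least $(1-C_1\eta)h^2$. We may assume that this property does not depend on $h$. There are at most $m_h(r)/(1-C_1\eta)$ cut intervals. We claim that every other interval satisfies
\begin{equation}\label{e:bridge}
R_h(s_h',r)-R_h(s_h,r)\to0 .
\end{equation}

Assume the claim, and consider a compact interval in $V_1$ that contains no limit of cut intervals. On it, $R_h(\cdot,r)$ is smooth outside the intervals $(s_h,s_h')$, its derivative is bounded in $L^2$, and its increments across those intervals vanish in the limit. So, after subtracting constants, it converges a.e.\ to an $H^1$ function. Hence the compact interval lies a.e.\ in a single $P_j$, and $R(\cdot,r)$ has no jump on it. By the slicing theorems for $BV$ functions and sets of finite perimeter \cite[Section~3.11]{AFP}, for a.e.\ $r$ this means that its interior does not meet $\Gamma$. This proves \eqref{e:rod}.

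\emph{Step 2: proof of \eqref{e:bridge}.} Put $x_h:=X(s_h,r)$ and
\begin{align*}
v_h(z)&:=h^{-1}\big(u_h-R_h(s_h,r)\big)(x_h+hz),\\
T_h[z]&:=h^{-1}\big(R_h(s'_h,r)-R_h(s_h,r)\big)[x_h+hz].
\end{align*}
Let $L$ be the limit of the matrices with columns $\partial_1X,\partial_2X,n$ at $x_h$. In the variable $z$, our portion of the rod eventually contains any compact subset of the prism $L((-1,\lambda+1)\times I\times I)$. In this portion $\int|e(v_h)|^2\le hM_h(r)\to0$, and the area of $J_{v_h}$ is less than $1-C_1\eta$.

Let $E:=L((1-\eta)I^3)$, and fix $\zeta\in\R^3$ with $|\zeta-\lambda Le_1|<\eta/8$. The segments $[z,z+\zeta]$, $z\in E$, lie in a compact subset of the prism. We apply Proposition~\ref{p:app}(2) at the two endpoints of the interval, where $\alpha_h^2\le hM_h(r)$. It shows that $v_h\to0$ in $L^2$ on $E$, and $v_h-T_h\to0$ in $L^2$ on $E+\zeta$, in each case outside a set of volume at most $\eta$.

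We have $|E|\ge1-C\eta$, and the chords of $E$ parallel to $\zeta$ have length at most $1+C\eta$, with $C$ absolute. So the set of $z\in E$ for which $[z,z+\zeta]$ meets $J_{v_h}$ has volume at most $(1+C\eta)(1-C_1\eta)$. If $C_1$ is large, the points $z\in E$ that avoid all three exceptional cases fill a volume at least $\eta$. For a.e.\ such $z$,
\[
T_h[z+\zeta]\cdot\zeta=(T_h-v_h)(z+\zeta)\cdot\zeta+v_h(z)\cdot\zeta+\int_0^1e(v_h)(z+s\zeta)\zeta\cdot\zeta\,\di s ,
\]
and the right-hand side tends to zero in $L^2$ on this set. By (A), the affine function $T_h\cdot\zeta$ tends to zero. Using three linearly independent vectors $\zeta$ we get $T_h\to0$, which implies \eqref{e:bridge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:flex}]
Let $\sup_h\G_h^2(u_h)<\infty$. By Theorem~\ref{t:dens} we may place ourselves in the setting of the two lemmas, which give \eqref{e:fl}. By Proposition~\ref{p:app}, $(u_h-\hat R_h)\circ\Phi_h\to0$ in measure. Hence $(u_h-c_h^j)\circ\Phi_h\to u$ in measure on $P_j\times I$.

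If $|P_j\cap D|>0$, then $c_h^j$ converges by (B). There is therefore at most one such $j$. For this $j$ we add the limit of $c_h^j$ to $R$ on $P_j$ and replace $c_h^j$ by $0$. This changes neither $\Gamma$ nor $\rho(u)$, and it gives $u=g$ on $D\cap S$. The compactness statement is proved. If $u_h$ itself converges, then (B) shows that all the $c^j_h$ converge. The partition is then trivial, and \eqref{e:fl} is the $\Gamma$-liminf inequality.

For the upper bound, let $\G_{\rm flex}(u)<\infty$ and $R:=R_u$. On $D\cap S$, the field $R$ is the rigid motion that locally represents $g$. For $d\in C_c^\infty(S\setminus\overline D;\R^3)$ we set
\[
u_h(x+sn):=\hat R(x+sn)+\tfrac12s^2d(x).
\]
By slicing $R\circ\pi\in GSBV^2(S_h;\RR)$, we see that $u_h\in GSBD^2(S_h)$ and that $J_{u_h}\subset\pi^{-1}(J_R)$ up to a negligible set. So $u_h$ is admissible and $\limsup_h\ell_h(u_h)\le\HH^1(J_R)$. By \eqref{e:hat},
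\[
h^{-1}e(u_h)\circ\Phi_h\to t\sym(M+d\otimes n)\quad\text{in }L^2,\qquad M\zeta:=\partial_{\zeta_{\rm tan}}\omega\times n .
\]
The restriction of this limit to $T_x\Sigma$ is $t\rho(u)$. Approximating the optimal $d$ in $L^2$ gives the $\Gamma$-limsup inequality.

Finally, $\G_{\rm flex}(g\one_{D})<\infty$, so the infima of $\G_h^2$ are bounded. Applying the compactness statement to almost minimizers, we find $u$ with
\[
\G_{\rm flex}(u)\le\liminf_h\inf\G_h^2\le\limsup_h\inf\G_h^2\le\inf\G_{\rm flex}.
\]
Thus $u$ is a minimizer and the infima converge.
\end{proof}

\end{document}
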